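\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{vide}[prop]{}
\newtheorem{defi}[prop]{Definition}
\newtheorem{nota}[prop]{Notation}
\numberwithin{equation}{prop}

\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DD}{\mathsf D}
\newcommand{\Dc}{\mathsf D_{\mathrm{coh}}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\un}{\mathbf 1}
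\newcommand{\Ah}{\widehat{\mathbb A}}
\newcommand{\RG}[1]{\mathbb R\underline{\Gamma}^\dagger_{#1}}
\newcommand{\Ddag}{\D^\dagger_{\PP}({}^\dagger T)_{\Q}}

\title{Coherent arithmetic $\D$-modules\\ and independence of the compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\PP$ be a proper smooth formal scheme over a complete discrete valuation ring of mixed characteristic with perfect residue field. Let $T$ be a divisor of its special fibre $P$, and let $Y$ be a closed subvariety of $P\setminus T$. We prove that the category of coherent $\Ddag$-modules supported on the closure of $Y$ depends only on $Y$, and so does the corresponding category of complexes. We assume no smoothness of $Y$ or of its closure, no Frobenius structure and no overcoherence. Coherence is moreover local on $Y$, so the categories of modules glue over an arbitrary variety. We also prove Theorems A and B for coherent $\Ddag$-modules whenever $P\setminus T$ is affine, with no projectivity or ampleness hypothesis.
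\end{abstract}

\tableofcontents

\section*{Introduction}

Fix a complete discrete valuation ring $\V$ of characteristic zero whose residue field $k$ is perfect of characteristic $p>0$. Over a field of characteristic zero, coherent $\D$-modules on a variety are defined by embedding it in a smooth one, and Kashiwara's theorem shows that the embedding is irrelevant. In rigid cohomology one also needs a compactification, and Berthelot's fibration theorem shows that overconvergent isocrystals depend on neither choice (see \cite[2.3]{Berig}). Berthelot's arithmetic $\D$-modules (see \cite{Be1}, \cite{Beintro}) require the same two choices. One writes a $k$-variety as $Y=X\setminus T$, where $X$ is a closed subvariety and $T$ a divisor in the special fibre $P$ of a proper smooth formal $\V$-scheme $\PP$. One then considers the coherent $\Ddag$-modules with support in $X$. This category should be attached to $Y$ alone. For $X=P$, this expectation already appears in \cite{Huy}.

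The known results are of two kinds. In the first kind, $X$ is smooth. Noot-Huyghe proved a birational invariance theorem in the setting $X=P$ (see \cite{NH03}). Caro proved that, for $X$ smooth, the category depends only on the pair $(Y,X)$ (see \cite[4.2.1]{Ca15a}). This does not suffice even for smooth $Y$, since smooth compactifications are not known to exist. In the second kind, coherence is replaced by Caro's stronger condition of overcoherence. Independence then holds for arbitrary $X$ (see \cite[3.2]{Ca04}, \cite[4.2]{Ca15a}), but basic coherent modules, such as the free ones, are excluded. Overcoherence is imposed because the comparison functor involves local cohomology, which does not preserve coherence in general. To our knowledge, the case of coherent modules and singular $X$ has remained open. Qin \cite{Qin} has recently constructed an intrinsic category of arithmetic $\D$-modules by means of analytic stacks. Here we work with Berthelot's own categories, and we neither use that theory nor compare with it.

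We prove the independence for all coherent modules and complexes, with $X$ and $Y$ arbitrary. The main point is that the comparison functor does preserve coherence, and that it does so along any smooth morphism between the open varieties. We deduce that coherence is local on $Y$, and not merely on $\PP$. This yields an abelian category of coherent arithmetic $\D$-modules on every $k$-variety. We then consider the case where $P\setminus T$ is affine. Huyghe \cite{Huy} proved that coherent $\Ddag$-modules are acyclic and generated by their global sections when $\PP$ is projective and $T$ is ample. We show that the affineness of $P\setminus T$ is enough.

The paper is organized as follows. In the first part we recall the cohomological operations, and we prove that coherence does not depend on the divisor $T$ used to cut out $Y$ (see \ref{chdiv}). The second part begins with an estimate showing that coherence is preserved by inverse image under a morphism which is \'etale only outside a divisor (see \ref{genet}). Since we are free to enlarge the divisor, an \'etale morphism of singular varieties can be put in this form (see \ref{etale}). Independence follows (see \ref{indep} and \ref{indepcor}). We then pass to a compactification on which a given open covering of $Y$ extends across the boundary. This proves that coherence is local (see \ref{local}) and allows us to glue (see \ref{general}). In the third part we construct an acyclic filtration of the sheaf of differential operators modulo a uniformizer (see \ref{Gacyc}). We deduce Theorems A and B from it by successive approximation (see \ref{AB}).

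\section*{Notation}

We write $\pi$ for a uniformizer of $\V$ and $K$ for its field of fractions. A variety is a reduced separated $k$-scheme of finite type. Subvarieties are locally closed. Divisors are identified with their supports and may be empty. All formal schemes are smooth, separated and quasi-compact over $\V$. They are denoted by calligraphic letters, and their special fibres by the corresponding roman letters. If $t$ is a function on $\PP$, then $V(t)$ is its zero set in $P$. Modules are left modules unless otherwise stated.

For a divisor $T$ of $P$, we use Berthelot's sheaves
\[
\widehat\D^{(m)}_{\PP}(T):=\widehat\B^{(m)}_{\PP}(T)\,\widehat\otimes\,\widehat\D^{(m)}_{\PP},
\qquad
\Ddag:=\varinjlim_m\widehat\D^{(m)}_{\PP}(T)\otimes\Q
\]
(see \cite[4.2]{Be1}). If $t$ lifts a local equation of $T$, then $\widehat\B^{(m)}_{\PP}(T)$ is the $p$-adic completion of $\OO_\PP[Z]/(t^{p^{m+1}}Z-p)$. Changing the multiplicities of $T$ replaces this system of algebras by a cofinal one.

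In local coordinates $x_1,\dots,x_d$, let $\partial^{[\alpha]}$, for $\alpha\in\mathbb N^d$, be the divided derivatives. The sheaf $\D_\PP^{(m)}$ has the $\OO_\PP$-basis $p^{\nu_m(\alpha)}\partial^{[\alpha]}$, where $\nu_m(\alpha):=\sum_i v_p(\lfloor\alpha_i/p^m\rfloor!)$. Since $\lfloor n/p\rfloor\le v_p(n!)\le 2n/p$, we have
\begin{equation}\tag{$*$}\label{nu}
|\alpha|/p^{m+1}-d\ \le\ \nu_m(\alpha)\ \le\ 2|\alpha|/p^{m+1}.
\end{equation}

We abbreviate Berthelot's category of quasi-coherent complexes as
\[
\DD(\PP):=\underrightarrow{LD}^{\mathrm b}_{\Q,\mathrm{qc}}(\widehat\D^{(\bullet)}_{\PP})
\]
(see \cite[4.2]{Beintro}, \cite[1.1]{Ca16}). Its objects are complexes of inductive systems indexed by the level. In this category, multiplication by $p$ and the transition morphisms $\E^{(\bullet)}\to\E^{(\bullet+1)}$ are invertible. The functor $\varinjlim$ passes to the limit over the level and tensors with $\Q$.

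\section{Coherent complexes on a frame}

\subsection{Cohomological operations}

We collect the results of the theory that are used in the first two parts.

\begin{vide}\label{ops}
Let $f\colon\PP'\to\PP$ be a morphism of formal schemes.
\begin{enumerate}
\item[(a)] There are functors $f^!\colon\DD(\PP)\to\DD(\PP')$ and $f_+\colon\DD(\PP')\to\DD(\PP)$, compatible with composition (see \cite[4.3]{Beintro}).

\item[(b)] Let $\otimes$ be the completed derived tensor product over $\OO_\PP$, shifted by $[-\dim P]$. Its unit is $\un_\PP:=\OO_\PP^{(\bullet)}[\dim P]$, and $f^!\un_\PP\simeq\un_{\PP'}$. The projection formula $f_+(\E'\otimes f^!\E)\simeq f_+\E'\otimes\E$ holds (see \cite[2.1]{Ca15b}).

\item[(c)] Suppose that $f$ is proper and smooth, and let $q_1,q_2$ be the projections of $\PP'\times_\PP\PP'$. Then $f^!f_+\simeq q_{1+}q_2^!$ (see \cite[3.1.8]{Ca04}, \cite[5.7]{Abe}).

\item[(d)] Each subvariety $Z$ of $P$ defines an endofunctor $\RG Z$ of $\DD(\PP)$ (see \cite[2.2]{Ca04}, \cite[3.2.1]{Ca07}, \cite[\S4]{Ca16}). There are functorial isomorphisms
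\begin{gather*}
\RG Z\E\simeq\RG Z\un_\PP\otimes\E,\qquad \RG Z\RG{Z'}\simeq\RG{Z\cap Z'},\\
f^!\RG Z\simeq\RG{f^{-1}(Z)}f^!,\qquad \RG Zf_+\simeq f_+\RG{f^{-1}(Z)},
\end{gather*}
as well as localization and Mayer--Vietoris triangles. If $T$ is a divisor, then $\RG{P\setminus T}$ is the completed derived tensor product with $\widehat\B_\PP^{(\bullet)}(T)$.

\item[(e)] If $f$ is a closed immersion, then $f_+f^!\simeq\RG{f(P')}$ (see \cite[1.15]{Ca09}).
\end{enumerate}
We write $\DD(Z,\PP)$ for the essential image of $\RG Z$, viewed as a full subcategory. On it, $\RG Z$ is canonically isomorphic to the identity. If $Z'$ is open in $Z$, then $\RG{Z'}\colon\DD(Z,\PP)\to\DD(Z',\PP)$ is left adjoint to the inclusion.
\end{vide}

\begin{vide}\label{cohfacts}
Let $T$ be a divisor of $P$. Restriction of scalars identifies $\underrightarrow{LD}^{\mathrm b}_{\Q,\mathrm{coh}}(\widehat\D^{(\bullet)}_{\PP}(T))$ with a full triangulated subcategory of $\DD(P\setminus T,\PP)$, compatibly with the above operations (see \cite[1.1]{Ca06}, \cite[\S3]{Ca16}). We call its objects \emph{$T$-coherent}. A $T$-coherent complex $\E$ is a \emph{module} if $\varinjlim\E$ is concentrated in degree $0$. We call a triangulated functor \emph{exact} if it sends modules to modules.
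\begin{enumerate}
\item[(a)] The functor $\varinjlim$ is an equivalence from the $T$-coherent complexes to $D^{\mathrm b}_{\mathrm{coh}}(\Ddag)$. For an object of $\DD(P\setminus T,\PP)$, being $T$-coherent is local on $\PP$ (see \cite[4.2.4]{Beintro}, \cite[\S2]{Ca16}). Idempotents split in $D^{\mathrm b}_{\mathrm{coh}}(\Ddag)$, so a direct summand of a $T$-coherent complex is $T$-coherent.

\item[(b)] Every object of $D^{\mathrm b}_{\mathrm{coh}}(\Ddag)$ is a perfect complex (see \cite{NH07}).

\item[(c)] A coherent $\Ddag$-module which vanishes outside $T$ is zero (see \cite[4.3.12]{Be1}). For $X$ closed in $P$, a $T$-coherent complex $\E$ lies in $\DD(X\setminus T,\PP)$ if and only if $\varinjlim\E$ is supported in $X$ (see \cite[2.2.9]{Ca04}).

\item[(d)] If $T'\supset T$ is a divisor, then $\RG{P\setminus T'}$ sends $T$-coherent complexes to $T'$-coherent ones. Now suppose that $f^{-1}(T)$ is a divisor. If $f$ is smooth of relative dimension $e$, then $f^![-e]$ is an exact functor from $T$-coherent to $f^{-1}(T)$-coherent complexes. If $f$ is proper, then $f_+$ sends $f^{-1}(T)$-coherent complexes to $T$-coherent ones (see \cite[4.3]{Beintro}, \cite[1.1]{Ca06}).

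\item[(e)] (Berthelot--Kashiwara.) Suppose that $f$ is a closed immersion and that $f^{-1}(T)$ is a divisor. Then $f_+$ and $f^!$ are quasi-inverse exact equivalences between the $f^{-1}(T)$-coherent complexes on $\PP'$ and the $T$-coherent complexes on $\PP$ supported in $f(P')$ (see \cite[5.3.3]{Beintro}, \cite[\S5]{Ca16}).
\end{enumerate}
\end{vide}

\subsection{Independence of the divisor}

\begin{defi}
A \emph{frame} is a pair $(Y,\PP)$, where $Y$ is a subvariety of $P$ which is closed in the complement of some divisor $T$. Such a divisor is called \emph{adapted} to $Y$. The frame is \emph{proper} if $\PP$ is proper over $\V$.

A \emph{morphism of frames} $f\colon(Y',\PP')\to(Y,\PP)$ is a morphism $f\colon\PP'\to\PP$ with $f(Y')\subset Y$. For such a morphism we put
\[
f^\natural:=\RG{Y'}\circ f^!\colon\DD(Y,\PP)\longrightarrow\DD(Y',\PP').
\]
By \ref{ops}, these functors are compatible with composition.
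\end{defi}

\begin{prop}\label{chdiv}
Let $(Y,\PP)$ be a frame and let $T_1,T_2$ be adapted divisors. An object $\E$ of $\DD(Y,\PP)$ is $T_1$-coherent if and only if it is $T_2$-coherent.
\end{prop}

\begin{proof}
The divisor $T_1\cup T_2$ is adapted, so we may assume $T_1\subset T_2$. Since $\E\simeq\RG{P\setminus T_2}\E$, $T_1$-coherence implies $T_2$-coherence by \ref{cohfacts}(d).

Conversely, suppose that $\E$ is $T_2$-coherent. The question is local on $\PP$. We may therefore assume that $\PP=\Spf A$, that $P$ is integral, that $Y\neq\emptyset$, and that $T_1=V(t)$ and $T_2=V(tu)$ with $t,u\in A$. Let $X$ be the closure of $Y$. The function $u$ is invertible on $Y=X\setminus V(t)$. Hence there are $v\in A$ and $n\ge1$ such that
\[
h:=t^n-uv
\]
vanishes on $X$. The function $v$ has no zero on $Y$. So $T_3:=V(tuv)$ is an adapted divisor containing $T_2$, and $\E$ is $T_3$-coherent.

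Let $q\colon\Ah^1_\PP\to\PP$ be the formal affine line, with coordinate $z$. Let $\gamma$ be the section $z=h$ and let $i$ be the zero section. Consider the divisor $S:=V(t(t^n-z))$. We have
\[
\gamma^{-1}(S)=T_3,\qquad i^{-1}(S)=T_1 .
\]
By \ref{cohfacts}(e), $\gamma_+\E$ is $S$-coherent. It is supported in $\gamma(X)$, which is contained in $i(P)$. By \ref{cohfacts}(e) again, $\gamma_+\E\simeq i_+\E_0$ for some $T_1$-coherent complex $\E_0$. Applying $q_+$ gives $\E\simeq\E_0$.
\end{proof}

\begin{nota}
Let $(Y,\PP)$ be a frame. An object of $\DD(Y,\PP)$ is \emph{coherent} if it is $T$-coherent for one adapted divisor $T$, and hence for all. The coherent objects form a category $\Dc(Y,\PP)$, and the modules among them form a category $\Coh(Y,\PP)$. By \ref{cohfacts}(a) and (c), $\Dc(Y,\PP)$ is the category of complexes in $D^{\mathrm b}_{\mathrm{coh}}(\Ddag)$ supported on the closure of $Y$. Likewise, $\Coh(Y,\PP)$ is the abelian category of coherent $\Ddag$-modules with this support.
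\end{nota}

\begin{coro}\label{push}
Let $f\colon(Y',\PP')\to(Y,\PP)$ be a morphism of frames.
\begin{enumerate}
\item[(a)] If $\PP'\to\PP$ and $Y'\to Y$ are proper, then $f_+$ sends $\Dc(Y',\PP')$ to $\Dc(Y,\PP)$.
\item[(b)] If $\PP'\to\PP$ is a closed immersion and $f(Y')=Y$, then $f_+$ and $f^\natural$ are quasi-inverse exact equivalences between these two categories.
\end{enumerate}
\end{coro}

\begin{proof}
We may discard the connected components of $\PP'$ which do not meet $Y'$. If $T$ is adapted to $Y$, then $f^{-1}(T)$ is now a divisor. It is adapted to $Y'$, because $Y'$ is proper over $P\setminus T$. By \ref{chdiv}, we may use this divisor to define $\Dc(Y',\PP')$. The two assertions then follow from \ref{ops}(d) and \ref{cohfacts}(d), (e).
\end{proof}

\section{Coherent arithmetic $\D$-modules on varieties}

\subsection{Inverse image: case of a morphism \'etale outside a divisor}

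For the sheaves $\Ddag$, the invertibility of the transfer morphism $\theta$ below goes back to Berthelot and Noot-Huyghe (see \cite{NH03}, and \cite{NHT} for curves). We need it for inductive systems and for morphisms which are not proper, so we give the estimate in full.

\begin{prop}\label{genet}
Let $g\colon\PP'\to\PP$ be a morphism. Let $T\subset P$ and $T'\subset P'$ be divisors such that $g^{-1}(T)\subset T'$ and $g$ is \'etale outside $T'$. Then $\RG{P'\setminus T'}\circ g^!$ is an exact functor from $T$-coherent complexes to $T'$-coherent complexes.
\end{prop}

\begin{proof}
Once coherence is known, exactness can be checked outside $T'$ by \ref{cohfacts}(c), and there it is \ref{cohfacts}(d). We prove coherence in three steps.

$(a)$ \emph{Reduction to the transfer module.} The question is local. We may assume that $\PP$ is affine with coordinates $x_1,\dots,x_d$, that $\PP'=\Spf A$ has coordinates $y_1,\dots,y_d$, that $P'$ is integral, and that $T'=V(t)$. Let $J$ be the matrix $(\partial g^*x_i/\partial y_j)$. Its determinant has no zero outside $T'$. After replacing $t$ by $t\det J$, we may assume that $tJ^{-1}$ has entries in $A$.

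By \ref{cohfacts}(a) and (b), it suffices to treat $\E=\widehat\D_\PP^{(\bullet)}(T)=\RG{P\setminus T}\widehat\D_\PP^{(\bullet)}$. Since $g^{-1}(T)\subset T'$, we have
\[
\RG{P'\setminus T'}g^!\E\simeq\RG{P'\setminus T'}g^!\widehat\D_\PP^{(\bullet)}.
\]
The sequence $(t,p)$ is regular. Hence $\B^{(m)}:=\OO_{\PP'}[Z]/(t^{p^{m+1}}Z-p)$ is the subalgebra $\OO_{\PP'}[p/t^{p^{m+1}}]$ of $\OO_{\PP'}[1/t]$. Put
\[
\mathcal N^{(m)}:=\B^{(m)}\otimes_{\OO_{\PP'}}\D^{(m)}_{\PP'},\qquad
\mathcal M^{(m)}:=\B^{(m)}\otimes_{\OO_{\PP'}}g^*\D^{(m)}_{\PP}.
\]
The $\OO_{\PP'}$-module $g^*\D_\PP^{(m)}$ is free. So the complex under study is the system of $p$-adic completions $\widehat{\mathcal M}^{(\bullet)}$. On the other hand, $\widehat{\mathcal N}^{(\bullet)}=\widehat\D^{(\bullet)}_{\PP'}(T')$. Acting on the section $1\otimes1$ defines compatible $\mathcal N^{(m)}$-linear maps $\theta\colon\mathcal N^{(m)}\to\mathcal M^{(m)}$. It suffices to prove that their completion is an isomorphism in $\DD(\PP')$.

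$(b)$ \emph{The inverse of $\theta$.} Introduce variables $\eta=(\eta_1,\dots,\eta_d)$ and put
\[
\xi_i:=\sum_{\beta\ne0}\partial_y^{[\beta]}(g^*x_i)\,\eta^\beta\in A[[\eta]].
\]
The map $\theta$ is dual to this substitution on the modules of principal parts. The substitution is invertible over $A[1/t]$, say $\eta^\beta=\sum_{|\alpha|\ge|\beta|}c_{\alpha\beta}\,\xi^\alpha$. Therefore $\theta$ becomes bijective after inverting $pt$, and
\begin{equation}\label{thetainv}
\theta^{-1}(1\otimes\partial_x^{[\alpha]})=\sum_{|\beta|\le|\alpha|}c_{\alpha\beta}\,\partial_y^{[\beta]}.
\end{equation}
Set $\eta=t\eta'$ and $\xi=t^2\xi'$. Then $t^2\xi'=tJ\eta'+t^2R(\eta')$, where the entries of $R$ are power series over $A$ of order at least $2$. Equivalently,
\[
tJ^{-1}\xi'=\eta'+tJ^{-1}R(\eta').
\]
The right side has coefficients in $A$ and linear part $\eta'$. So $\eta'$ is a power series in $\xi'$ with coefficients in $A$. It follows that $c_{\alpha\beta}\in t^{-2|\alpha|}A$.

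$(c)$ \emph{Change of level.} Put $r=p^{m+3}$. We have $p^{\lceil2|\alpha|/r\rceil}t^{-2|\alpha|}\in\B^{(m+2)}$. For $|\beta|\le|\alpha|$, the inequalities \eqref{nu} give
\[
d+1+\nu_m(\alpha)-\nu_{m+2}(\beta)\ \ge\ 1+(p^2-2)|\alpha|/r\ \ge\ \lceil2|\alpha|/r\rceil .
\]
Together with \eqref{thetainv}, this shows that $\sigma:=p^{d+1}\theta^{-1}$ maps $\mathcal M^{(m)}$ into $\mathcal N^{(m+2)}$. The maps $\sigma$ are $\mathcal N^{(m)}$-linear and compatible as $m$ varies. Both $\sigma\theta$ and $\theta\sigma$ equal $p^{d+1}$ times the transition map from level $m$ to level $m+2$. These identities persist after completion, so the completion of $\theta$ is invertible in $\DD(\PP')$.
\end{proof}

\subsection{Inverse image: case of an \'etale morphism of varieties}

\begin{theo}\label{etale}
Let $f\colon(Y',\PP')\to(Y,\PP)$ be a morphism of frames such that $Y'\to Y$ is \'etale. Then $f^\natural$ induces an exact functor $\Dc(Y,\PP)\to\Dc(Y',\PP')$.
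\end{theo}

\begin{proof}
The assertion is local on $\PP'$. We may assume that $\PP$ and $\PP'$ are affine with integral special fibres, that $Y'\neq\emptyset$, and that there are adapted divisors $T=V(t)$ and $T'=V(t')$. Factor $f$ as a closed immersion $\PP'\hookrightarrow\Ah^n_\PP$ followed by the projection. Lifting $t'$ shows that $(Y',\Ah^n_\PP)$ is a frame. By \ref{push}(b), we may assume that $\PP'=\Ah^n_\PP$, with coordinates $z_1,\dots,z_n$, and that $f$ is the projection. By \ref{chdiv}, we may multiply $t'$ by any function which has no zero on $Y'$. In particular we may assume that $t$ divides $t'$.

The affine scheme $W:=\mathbb A^n_Y\setminus T'$ is closed in $P'\setminus T'$ and smooth over $Y$. It contains $Y'$ as a closed subscheme, with ideal $I$. Since $Y'$ is \'etale over $Y$, the map $I/I^2\to\Omega^1_{W/Y}|_{Y'}$ is an isomorphism. Thus $I/I^2$ is free of rank $n$. Lift a basis and clear denominators by powers of $t'$. We obtain functions $h_1,\dots,h_n$ on $\PP'$ whose restrictions to $W$ lie in $I$ and form a basis of $I/I^2$.

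The determinant $\Delta:=\det(\partial h_i/\partial z_j)$ has no zero on $Y'$. By Nakayama's lemma, there is a function $w$ on $\PP'$, with no zero on $Y'$, such that $wI\subset(h_1,\dots,h_n)$ on $W$. Replace $t'$ by $t'\Delta w$, and define
\[
g:=(f,h_1,\dots,h_n)\colon\PP'\longrightarrow\Ah^n_\PP .
\]
Let $q$ and $i$ be the projection and the zero section of the target. Then $f=q\circ g$, the morphism $g$ is \'etale outside $T'$, and
\[
Y'=(P'\setminus T')\cap g^{-1}(i(P))\cap f^{-1}(Y).
\]
For $\E\in\DD(Y,\PP)$, the formulas \ref{ops}(d), (e) now give
\[
f^\natural\E\ \simeq\ \RG{P'\setminus T'}\,g^!\,\RG{i(P)}\,q^!\E
\ \simeq\ \RG{P'\setminus T'}\,g^!\,i_+i^!q^!\E
\ \simeq\ \RG{P'\setminus T'}\,g^!\,i_+\E .
\]
The functor $i_+$ is exact and sends $T$-coherent complexes to $q^{-1}(T)$-coherent ones. Since $g^{-1}(q^{-1}(T))\subset T'$, we conclude by \ref{genet}.
\end{proof}

\subsection{Independence of the frame}

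\begin{lemm}\label{formal}
Let $f\colon(Y',\PP')\to(Y,\PP)$ be a morphism of frames. Suppose that $\PP'\to\PP$ is proper and smooth and that $Y'\to Y$ is an isomorphism. Then $f^\natural$ and $f_+$ are quasi-inverse equivalences between $\DD(Y,\PP)$ and $\DD(Y',\PP')$.
\end{lemm}

\begin{proof}
Let $q_1,q_2$ be the projections and $\delta$ the diagonal of $\PP'\times_\PP\PP'$. As sets,
\[
q_1^{-1}(Y')\cap q_2^{-1}(Y')=\delta(Y')=\delta(P')\cap q_2^{-1}(Y').
\]
For $\E'\in\DD(Y',\PP')$, we deduce from \ref{ops}(c), (d), (e) that
\[
f^\natural f_+\E'\simeq\RG{Y'}q_{1+}q_2^!\E'
\simeq q_{1+}\RG{\delta(P')}q_2^!\E'
\simeq q_{1+}\delta_+\delta^!q_2^!\E'\simeq\E'.
\]

Under the hypotheses of the lemma, Caro proved that $f^\natural$ and $f_+$ are quasi-inverse on overcoherent complexes (see \cite[3.2]{Ca04} and \cite[4.2]{Ca15a}; see \cite[\S5]{Ca16} for the passage to inductive systems). We use this only for the overcoherent complex $\RG Y\un_\PP$. For it, the theorem says that $f_+\RG{Y'}\un_{\PP'}\simeq\RG Y\un_\PP$. For $\E\in\DD(Y,\PP)$, the projection formula then gives
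\[
f_+f^\natural\E\simeq f_+(\RG{Y'}\un_{\PP'}\otimes f^!\E)\simeq\RG Y\un_\PP\otimes\E\simeq\E .
\]
Both isomorphisms are functorial.
\end{proof}

\begin{theo}\label{indep}
Under the hypotheses of \ref{formal}, the functors $f^\natural$ and $f_+$ are quasi-inverse exact equivalences between $\Dc(Y,\PP)$ and $\Dc(Y',\PP')$.
\end{theo}

\begin{proof}
The equivalences of \ref{formal} preserve coherence by \ref{etale} and \ref{push}(a). The functor $f^\natural$ is exact by \ref{etale}, and therefore so is its quasi-inverse.
\end{proof}

\begin{coro}\label{indepcor}
Let $(Y,\PP_1)$ and $(Y,\PP_2)$ be two proper frames with the same variety $Y$. There is a canonical exact equivalence $\Dc(Y,\PP_1)\cong\Dc(Y,\PP_2)$, and these equivalences are transitive. In particular $\Coh(Y,\PP_1)\cong\Coh(Y,\PP_2)$.
\end{coro}

\begin{proof}
Embed $Y$ diagonally in $P_1\times P_2$. If $T_1\subset P_1$ is adapted, then so is $T_1\times P_2$, so $(Y,\PP_1\times\PP_2)$ is a frame. Apply \ref{indep} to the two projections. For three frames, transitivity follows by using the triple product, since the functors $f^\natural$ are compatible with composition.
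\end{proof}

\begin{vide}
The same argument treats partial compactifications. Suppose that $\PP_i$ is open in a proper formal scheme $\QQ_i$, and that the embeddings of $Y$ extend to closed immersions $X\hookrightarrow P_i$ of one variety $X$ containing $Y$ as an open subset. Then $X$ is closed in each of $P_1\times Q_2$, $P_1\times P_2$ and $Q_1\times P_2$. Restriction and extension by zero identify the coherent complexes supported in $X$ on these three formal schemes. By \ref{indep}, $\Dc(Y,\PP_1)\cong\Dc(Y,\PP_2)$. This removes the smoothness hypothesis on $X$ from \cite[4.2.1]{Ca15a}.
\end{vide}

\subsection{Local nature of coherence and gluing}

An analogue of the next theorem for $F$-isocrystals is \cite[2.1.4]{Ca07}. There, coherence of the global object is a hypothesis. Here it is the conclusion.

\begin{theo}\label{local}
Let $(Y,\PP)$ be a frame, and let $(Y_\alpha)$ be an open covering of $Y$ such that each $(Y_\alpha,\PP)$ is a frame. An object $\E$ of $\DD(Y,\PP)$ belongs to $\Dc(Y,\PP)$ if and only if $\RG{Y_\alpha}\E\in\Dc(Y_\alpha,\PP)$ for all $\alpha$. The same holds with $\Coh$ in place of $\Dc$.
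\end{theo}

\begin{proof}
Necessity is a case of \ref{etale}. For sufficiency, we may assume that $\PP$ is affine, that $P$ is integral and that $Y\ne\emptyset$. By necessity, we may refine the covering. So we assume that it consists of nonempty sets $Y_\alpha=Y\setminus V(g_\alpha)$ for $0\le\alpha\le r$, where the $g_\alpha$ are functions on $\PP$.

Let $f\colon\PP':=\widehat{\mathbb P}^r_\PP\to\PP$ be the projection. Let $Y'\subset P'$ be the graph of $[g_0:\dots:g_r]\colon Y\to\mathbb P^r_k$. If $T$ is adapted to $Y$, then $f^{-1}(T)$ is adapted to $Y'$. Let $\PP'_\alpha$ be the $\alpha$-th standard chart of $\PP'$. The morphism $f$ restricts to a morphism of frames
\[
f_\alpha\colon(Y'\cap P'_\alpha,\PP'_\alpha)\longrightarrow(Y_\alpha,\PP),
\]
which is an isomorphism on the underlying varieties. We have $(f^\natural\E)|_{\PP'_\alpha}\simeq f_\alpha^\natural\RG{Y_\alpha}\E$. This complex is coherent by \ref{etale}, and hence $(f^{-1}(T)\cap P'_\alpha)$-coherent by \ref{chdiv}. The charts $\PP'_\alpha$ cover $\PP'$, so $f^\natural\E$ is coherent. By \ref{formal} and \ref{push}(a), $\E\simeq f_+f^\natural\E$ is coherent.

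Suppose moreover that each $\RG{Y_\alpha}\E$ is a module. For $i\ne0$, the sheaf $\mathcal H^i(\varinjlim\E)$ then vanishes near every point of $Y$. It thus vanishes outside $T$, and it is zero by \ref{cohfacts}(c).
\end{proof}

\begin{coro}\label{smooth}
Let $f\colon(Y',\PP')\to(Y,\PP)$ be a morphism of frames such that $Y'\to Y$ is smooth of relative dimension $e$. Then $f^\natural[-e]$ induces an exact functor $\Dc(Y,\PP)\to\Dc(Y',\PP')$.
\end{coro}

\begin{proof}
We may assume that $\PP'$ is affine. By \ref{local}, we may also shrink $Y'$. So we may assume that there are $e$ functions on $\PP'$ which induce an \'etale morphism $Y'\to\mathbb A^e_Y$. Then $f$ factors through the frame $(\mathbb A^e_Y,\Ah^e_\PP)$. We conclude by \ref{etale} and \ref{cohfacts}(d).
\end{proof}

\begin{nota}
Let $Y$ be an arbitrary subvariety of $P$. Call an open subset $W$ of $Y$ \emph{framed} if $(W,\PP)$ is a frame. Framed open subsets are stable under intersection. They form a basis of $Y$, because the complement of a dense affine open subset of $P$ is a divisor.

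We define $\Coh(Y,\PP)$ as the full subcategory of those $\E\in\DD(Y,\PP)$ such that $\RG W\E\in\Coh(W,\PP)$ for every framed $W$. By \ref{local}, it suffices to check this on one covering, and the definition agrees with the previous one when $(Y,\PP)$ is a frame.
\end{nota}

\begin{prop}\label{stack}
The categories $\Coh(W,\PP)$, for $W$ open in $Y$, form a stack on $Y$.
\end{prop}

\begin{proof}
Let $W=W_1\cup W_2$, put $W_{12}=W_1\cap W_2$, and let $\E,\F\in\Coh(W,\PP)$. For $W'$ open in $W$, put
\[
h^n(W'):=\Hom(\RG{W'}\E,\RG{W'}\F[n])=\Hom(\E,\RG{W'}\F[n]).
\]
The Mayer--Vietoris triangle gives exact sequences
\[
h^{n-1}(W_{12})\to h^n(W)\to h^n(W_1)\oplus h^n(W_2)\to h^n(W_{12}).
\]
For $n<0$, the group $h^n$ vanishes on framed open subsets, since there we are dealing with modules. It therefore vanishes on every open subset, by induction on the number of framed open subsets needed to cover it. The case $n=0$ now shows that morphisms glue uniquely.

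Let $\E_i\in\Coh(W_i,\PP)$ for $i=1,2$, and let $\vartheta\colon\RG{W_{12}}\E_2\to\RG{W_{12}}\E_1$ be an isomorphism. Choose a distinguished triangle
\[
\E\longrightarrow\E_1\oplus\E_2\longrightarrow\RG{W_{12}}\E_1\longrightarrow\E[1],
\]
where the second arrow is restriction on $\E_1$, and restriction followed by $-\vartheta$ on $\E_2$. Applying $\RG{W_i}$ shows that $\RG{W_i}\E\to\E_i$ is an isomorphism, compatibly with $\vartheta$. Hence $\E\in\Coh(W,\PP)$, and $\E$ glues $\E_1$ and $\E_2$. Since $Y$ is noetherian, the case of an arbitrary covering follows by induction.
\end{proof}

We can now treat an arbitrary variety. For $F$-isocrystals on smooth varieties, the corresponding gluing is carried out in \cite[2.2]{Ca07}.

\begin{defi}
Let $Y$ be a variety. A \emph{chart} of $Y$ is a proper frame $(W,\QQ)$ in which $W$ is an open subset of $Y$. A morphism of charts is a morphism of frames which induces an inclusion of open subsets. Every affine open subset of $Y$ underlies a chart with $\QQ$ a projective space.

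A \emph{coherent arithmetic $\D$-module on $Y$} consists of the following data:
\begin{itemize}
\item for each chart, an object $\E_{(W,\QQ)}$ of $\Coh(W,\QQ)$;
\item for each morphism of charts $f\colon(W',\QQ')\to(W,\QQ)$, an isomorphism $f^\natural\E_{(W,\QQ)}\simeq\E_{(W',\QQ')}$, these isomorphisms being compatible with composition.
\end{itemize}
With the obvious morphisms, these objects form a category $\Coh(Y/K)$.
\end{defi}

\begin{theo}\label{general}
Let $Y$ be a variety.
\begin{enumerate}
\item[(a)] The category $\Coh(Y/K)$ is abelian.
\item[(b)] For every proper frame $(Y,\PP)$, evaluation is an equivalence $\Coh(Y/K)\cong\Coh(Y,\PP)$.
\item[(c)] The categories $\Coh(W/K)$, for $W$ open in $Y$, form a stack on $Y$.
\end{enumerate}
\end{theo}

\begin{proof}
The functors $f^\natural$ are exact by \ref{etale}, so kernels and cokernels are formed chart by chart. This proves (a).

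For (b), let $(W,\QQ)$ be a chart, and consider the morphisms of charts
\[
(W,\QQ)\xleftarrow{\ q_1\ }(W,\QQ\times\PP)\xrightarrow{\ q_2\ }(Y,\PP).
\]
By \ref{indep}, $q_1^\natural$ is an equivalence. For $\E\in\Coh(Y,\PP)$, put $\E_{(W,\QQ)}:=(q_1^\natural)^{-1}q_2^\natural\E$. The above diagram is functorial in the chart, so these objects define a functor to $\Coh(Y/K)$. The structure isomorphisms for $q_1$ and $q_2$ show that every object of $\Coh(Y/K)$ is recovered in this way from its value on $(Y,\PP)$. Conversely, pulling back along the diagonal $(Y,\PP)\to(Y,\PP\times\PP)$ shows that $\E_{(Y,\PP)}\simeq\E$.

For (c), take a descent datum for an open covering $(Y_\alpha)$, and let $(W,\QQ)$ be a chart. Evaluate the datum on the charts $(W',\QQ)$, where $W'$ is a framed open subset of some $W\cap Y_\alpha$. By \ref{stack}, these values glue to an object of $\Coh(W,\QQ)$. The structure isomorphisms and the morphisms glue uniquely, again by \ref{stack}.
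\end{proof}

\section{Theorems A and B on an affine open subset}

In this part, $\PP$ is a proper formal scheme and $T$ is a divisor of $P$ such that $U:=P\setminus T$ is affine. We write $j\colon U\hookrightarrow P$ for the inclusion and put $\D:=\Ddag$. Treating the connected components separately, we assume that $P$ is integral, of dimension $d$. The symbols $\D_P$, $\D_U$ and $\D_\PP$ denote Grothendieck's sheaves of differential operators, with local basis $\partial^{[\alpha]}$.

We solve \v Cech cocycles modulo successive powers of $\pi$ while controlling the order of poles, as Meredith \cite{Mer} does for weak formal schemes. For overconvergent functions, the corresponding statement without ampleness follows from L\"utkebohmert's theorem on enlarging affinoids \cite{Lut}. For differential operators, the orders of the operators must be controlled together with those of the poles.

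\subsection{An acyclic filtration modulo $\pi$}

The first lemma is due to Goodman \cite{Goo}. We recall the proof.

\begin{lemm}\label{goodman}
There exist an integral projective variety $X$, a morphism $\rho\colon X\to P$ which is an isomorphism over $U$, and an ample effective Cartier divisor $H$ on $X$ with support $X\setminus U$.
\end{lemm}

\begin{proof}
Embed $U$ in an affine space. Let $X_0$ be its projective closure and $H_0$ the divisor at infinity. The closure of $U$ in $X_0\times P$ is proper over $X_0$ and is an isomorphism over $U$. By \cite[I.5.7.12]{RG}, it is dominated by a blow-up $b\colon X\to X_0$ whose centre is disjoint from $U$. Let $E$ be the exceptional divisor. For $n$ large, $H:=nb^*H_0-E$ is ample and effective, with support $X\setminus U$. The dense open immersion $U\to\rho^{-1}(U)$ is a section of a separated morphism, so it is an isomorphism.
\end{proof}

\begin{nota}
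For $s\ge0$, put $\F_s:=\rho_*\OO_X(sH)$. These coherent sheaves form an increasing, exhaustive and multiplicative filtration of $j_*\OO_U$, with $\F_0=\OO_P$. Since $H$ is ample, the $\OO_P$-algebra $\bigoplus_s\F_s$ is of finite type.

Let $\mathcal T$ be the tangent sheaf of $P$, and let $\D_{P,\le r}$ be the sheaf of operators of order at most $r$. The quotient $\D_{P,\le r}/\D_{P,\le r-1}$ is the divided power $\Gamma^r\mathcal T$.
\end{nota}

\begin{lemm}\label{serre}
There is an integer $c_0\ge1$ such that $H^q(P,\F_s\otimes\Gamma^r\mathcal T)=0$ for all $q\ge1$, $r\ge0$ and $s\ge c_0(r+1)$.
\end{lemm}

\begin{proof}
Choose $s_0\ge1$ such that $R^q\rho_*\OO_X(sH)=0$ and $H^q(X,\OO_X(sH))=0$ for all $q\ge1$ and $s\ge s_0$. For $s\ge s_0$, the group in question is $H^q(X,\Gamma^r(\rho^*\mathcal T)(sH))$.

Choose a left resolution of $\rho^*\mathcal T$ whose $n$-th term is a finite sum of copies of $\OO_X(-l_nH)$, with $l_n\ge0$. Put $l:=\max_{n\le d}l_n$. Let $\mathcal K_\bullet$ be the simplicial module attached to this resolution by the Dold--Kan correspondence. Since $\rho^*\mathcal T$ is locally free, the augmentation $\mathcal K_\bullet\to\rho^*\mathcal T$ is locally a simplicial homotopy equivalence. Hence $\Gamma^r\mathcal K_\bullet$ is a resolution of $\Gamma^r(\rho^*\mathcal T)$.

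The module $\mathcal K_n$ is a finite sum of terms of index at most $n$ of the original resolution. So for $n\le d$, the sheaf $\Gamma^r\mathcal K_n$ is a sum of line bundles $\OO_X(-iH)$ with $0\le i\le rl$. If $s\ge s_0+rl$, these terms are acyclic after twisting by $sH$. Since $\dim X=d$, dimension shifting gives the required vanishing. We take $c_0=\max(s_0,l)$.
\end{proof}

\begin{vide}\label{lifts}
Fix a finite covering $(\PP_i)_{i\in S}$ of $\PP$ by nonempty affine open subsets, each having coordinates and an equation for $T$. For a nonempty subset $I$ of $S$, write $\PP_I:=\bigcap_{i\in I}\PP_i=\Spf A_I$. On each $\PP_I$, fix coordinates and a lift $t_I\in A_I$ of an equation of $T$.

Choose finitely many elements $f_1,f_2,\dots$ of $A_I[1/t_I]$, with weights $w_1,w_2,\dots\ge1$, as follows. The reduction of $f_l$ lies in $\F_{w_l}(P_I)$, and these reductions generate the graded algebra $\bigoplus_s\F_s(P_I)$. We include among the $f_l$ the element $1$, with weight $1$, and the element $1/t_I$. Let $F_{I,s}$ be the $A_I$-module spanned by the monomials of weight $s$ in the $f_l$. This is an increasing, exhaustive and multiplicative filtration of $A_I[1/t_I]$, and $F_{I,s}$ maps onto $\F_s(P_I)$.
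\end{vide}

\begin{lemm}\label{Fprops}
There is an integer $e\ge1$ such that, for all $I$, $s$ and $\alpha$,
\begin{enumerate}
\item[(a)] $F_{I,s}\subset t_I^{-es}A_I$ and $t_I^{-s}A_I\subset F_{I,es}$;
\item[(b)] $\partial^{[\alpha]}F_{I,s}\subset F_{I,s+e|\alpha|}$;
\item[(c)] $F_{I,s}\cap\pi A_I[1/t_I]\subset\pi F_{I,s+e}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Each assertion remains true when $e$ increases, so we may treat them separately and for one $I$. Assertion (a) holds because the $f_l$ are finite in number and include $1/t_I$.

If $f_l\in t_I^{-n}A_I$, then $\partial^{[\alpha]}f_l\in t_I^{-n-|\alpha|}A_I$. By (a), for $e$ large we have $\partial^{[\alpha]}f_l\in F_{I,e|\alpha|}$ for all $l$ and all $\alpha\ne0$. Assertion (b) follows by the Leibniz rule.

For (c), consider the noetherian graded ring $R:=\bigoplus_sF_{I,s}z^s\subset A_I[1/t_I][z]$. Its ideal $R\cap\pi A_I[1/t_I][z]$ is finitely generated. Since the filtration is exhaustive, each generator is sent into $\pi R$ by some power of $z$. A single power $z^e$ therefore works for the whole ideal.
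\end{proof}

\begin{nota}
Put $a:=e+2c_0$. For $n\ge1$, define
\[
G_{I,n}:=\bigoplus_{|\alpha|\le n}F_{I,an-e|\alpha|}\,\partial^{[\alpha]},
\qquad
\G_n:=\sum_{r\le n}\F_{an-er}\,\D_{P,\le r}\ \subset\ j_*\D_U .
\]
The $G_{I,n}$ form an increasing exhaustive filtration of the ring $A_I[1/t_I]\otimes_{A_I}\D_\PP(\PP_I)$. Reduction modulo $\pi$ maps $G_{I,n}$ onto $\G_n(P_I)$.

The product $f\partial^{[\alpha]}\cdot f'\partial^{[\beta]}$ is an integral combination of the operators $f\,\partial^{[\gamma]}(f')\,\partial^{[\alpha+\beta-\gamma]}$ with $\gamma\le\alpha$. So \ref{Fprops}(b) and (c) give
\begin{equation}\label{Gmult}
G_{I,n}\,G_{I,n'}\subset G_{I,n+n'},\qquad
\ker\bigl(G_{I,n}\to\G_n(P_I)\bigr)\subset\pi G_{I,n+e}.
\end{equation}
\end{nota}

\begin{prop}\label{Gacyc}
We have $H^q(P,\G_n)=0$ for all $q\ge1$ and $n\ge1$.
\end{prop}

\begin{proof}
The graded pieces of $\G_n$ for the order filtration are the sheaves $\F_{an-er}\otimes\Gamma^r\mathcal T$, for $0\le r\le n$. Since $an-er\ge2c_0n\ge c_0(r+1)$, they are acyclic by \ref{serre}.
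\end{proof}

\subsection{Weak completion}

\begin{nota}
Let $\widehat D_I$ be the $\pi$-adic completion of $A_I[1/t_I]\otimes_{A_I}\D_\PP(\PP_I)$. It is the ring of sections of the completion of $\D_\PP$ over $\PP_I\setminus T$, and it has no $\pi$-torsion. For $N,n\ge1$, put
\[
\Lambda_I(N,n):=\Bigl\{\sum_{i\ge0}\pi^iQ_i\ :\ Q_i\in G_{I,n+Ni}\Bigr\}\subset\widehat D_I,
\qquad
\Lambda_I:=\bigcup_{N,n}\Lambda_I(N,n).
\]
We also put $\overline D_I:=\D_U(U\cap P_I)$ and $D^{(m)}_I:=H^0(\PP_I,\widehat\D_\PP^{(m)}(T))$. The natural map $D_I^{(m)}\to\widehat D_I$ is injective, as follows from \cite[4.3.3]{Be1}.
\end{nota}

\begin{lemm}\label{Lambda}
For all sufficiently large $N$, and for all $n,n'\ge1$ and $I\subset J$, the following hold.
\begin{enumerate}
\item[(a)] $\Lambda_I(N,n)\Lambda_I(N,n')\subset\Lambda_I(N,n+n')$.
\item[(b)] $\Lambda_I(N,n)\cap\pi\widehat D_I\subset\pi\Lambda_I(N,n+N)$.
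\item[(c)] Restriction maps $\Lambda_I(N,n)$ into $\Lambda_J(N,n)$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(d)] $\Lambda_I$ is a ring, $\Lambda_I/\pi\Lambda_I=\overline D_I$, and $\pi$ lies in the Jacobson radical of $\Lambda_I$.
\item[(e)] $D_I^{(m)}\subset\Lambda_I$ for all $m$, and $\Lambda_I[1/p]=\D(\PP_I)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Assertions (a) and (b) follow from \eqref{Gmult} as soon as $N\ge e$. They imply the first two claims of (d). If $x\in\Lambda_I(N,n)$, then the series $\sum_{l\ge1}\pi^lx^l$ lies in $\Lambda_I(\max(N,n),1)$ by (a). Hence $1-\pi x$ is invertible, which completes (d).

We prove (c). On $\PP_J$ we have $t_I=ut_J+\pi v$, with $u\in A_J^\times$ and $v\in A_J$. Expand $1/t_I$ as a geometric series and use \ref{Fprops}(a). We find that each generator $f_l$ attached to $I$ restricts to a series $\sum_i\pi^i\varphi_i$ with $\varphi_i\in F_{J,C(i+1)}$, for some constant $C$. The reduction of $f_l$ lies in $\F_{w_l}(P_J)$. After modifying $\varphi_0$ and $\varphi_1$, we may therefore assume that $\varphi_0\in F_{J,w_l}$. For $N$ large, we then have $\varphi_i\in F_{J,w_l+Ni}$ for all $i$ and all $l$. By multiplicativity, $F_{I,s}$ restricts into $\sum_i\pi^iF_{J,s+Ni}$ for every $s$. In addition, a divided derivative of order $r$ on $\PP_I$ restricts to an $A_J$-linear combination of divided derivatives of order at most $r$ on $\PP_J$. Hence $G_{I,n}$ restricts into $\Lambda_J(N,n)$ for every $n$, and (c) follows.

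We prove (e). By \ref{Fprops}(a), $\Lambda_I$ consists of the series $\sum_i\pi^iQ_i$ for which there is a constant $C$ with
\begin{equation}\label{naive}
Q_i\in\bigoplus_{|\alpha|\le C(i+1)}t_I^{-C(i+1)}A_I\,\partial^{[\alpha]}\qquad\text{for all } i.
\end{equation}
Put $r=p^{m+1}$. An element of $D_I^{(m)}$ is a convergent $A_I$-linear combination of the operators $(p/t_I^r)^lp^{\nu_m(\alpha)}\partial^{[\alpha]}$. Such an operator is $p^i$ times $t_I^{-rl}\partial^{[\alpha]}$, where $i=l+\nu_m(\alpha)$. Here $rl\le ri$, and $|\alpha|\le r(i+d)$ by \eqref{nu}. Therefore $D_I^{(m)}\subset\Lambda_I$.

Conversely, if $Q_i$ satisfies \eqref{naive}, then \eqref{nu} shows that $p^{1+\lceil3C(i+1)/r\rceil}Q_i\in D_I^{(m)}$. When $3C/r<v_p(\pi)$, the series $\sum_i\pi^iQ_i$ thus converges in $D_I^{(m)}[1/p]$. Since $\D(\PP_I)=\bigcup_mD_I^{(m)}[1/p]$, this proves (e).
\end{proof}

\subsection{Acyclicity and generation by global sections}

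\begin{vide}
By a \emph{diagram} we mean a functor on the ordered set of nonempty subsets of $S$. Thus $D^{(m)}_\bullet$, $\Lambda_\bullet$ and $\overline D_\bullet$ are diagrams of rings. For a complex $M$ of diagrams of abelian groups, $\check C(M)$ denotes the total alternating \v Cech complex. The functor $\check C$ preserves quasi-isomorphisms.

Let $R_\bullet$ be a diagram of rings. We write $R[I]$ for the $R_\bullet$-module whose value at $J$ is $R_J$ if $J\supset I$, and $0$ otherwise. It satisfies $\Hom(R[I],M)=M_I$. A finite direct sum of such modules will be called \emph{finite free}. On each component, a morphism between finite free modules is right multiplication by a matrix.
\end{vide}

\begin{vide}\label{resol}
Let $\E$ be a coherent $\D$-module. We use the following facts from \cite[3.3, 3.4, 3.6, 4.3]{Be1}. There exist an integer $m$ and a coherent $\widehat\D_\PP^{(m)}(T)$-module $\E_m$ from which $\E$ is obtained by extension of scalars. The rings $D_I^{(m)}$ are noetherian. The maps $D_I^{(m)}\to\D(\PP_I)$ and $D_I^{(m)}\to D_J^{(m)}$, for $I\subset J$, are flat. The $D_I^{(m)}$-module $\E_m(\PP_I)$ is finitely generated, and its extensions of scalars along these two maps are $\E(\PP_I)$ and $\E_m(\PP_J)$. Finally, $\E|_{\PP_I}$ is acyclic and generated by $\E(\PP_I)$.

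By noetherianity, the diagram $\E_m(\PP_\bullet)$ has a resolution $L$ by finite free $D_\bullet^{(m)}$-modules, placed in degrees $\le0$. Put
\[
C:=\check C(\Lambda_\bullet\otimes L),\qquad
\overline L:=\overline D_\bullet\otimes L,\qquad
\overline C:=\check C(\overline L)=C/\pi C,
\]
where the tensor products are taken componentwise over $D_\bullet^{(m)}$. By flatness and \ref{Lambda}(e),
\begin{equation}\label{compute}
H^q(\PP,\E)=H^q(C)[1/p].
\end{equation}

Each term $C^q$ is a finite direct sum of modules $\Lambda_J$. We define $C^q(N,n)$ and $G_nC^q$ by taking $\Lambda_J(N,n)$ and $G_{J,n}$ in each summand. Both have the same image in $\overline C^q$, which we denote by $G_n\overline C^q$.

For $I\subset J$, the map $D_J^{(m)}\otimes L_I\to L_J$ is a quasi-isomorphism between bounded above complexes of free modules. It is therefore a homotopy equivalence, and so is $\overline D_J\otimes_{\overline D_I}\overline L_I\to\overline L_J$. Hence each diagram $H^i(\overline L)$ is the diagram of sections of a quasi-coherent $\D_U$-module. Put $\overline D:=\D_U(U)$. Since $U$ is affine, there are $\overline D$-modules $M^i$ such that
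\begin{equation}\label{cart}
H^i(\overline L)=\overline D_\bullet\otimes_{\overline D}M^i,\qquad H^i(\overline C)=M^i .
\end{equation}
\end{vide}

In the next lemma it is essential that the loss $c$ be additive and independent of $n$. A multiplicative loss would produce series which are not overconvergent.

\begin{lemm}\label{control}
For each $q\ge1$ there is an integer $c$ with the following property. For every $n\ge1$, every cocycle in $G_n\overline C^q$ is the coboundary of an element of $G_{n+c}\overline C^{q-1}$.
\end{lemm}

\begin{proof}
$(a)$ Let $Q_\bullet$ be a right $\overline D_\bullet$-module with $H^q(\check C(Q_\bullet))=0$ for all $q\ge1$. We claim that
\begin{equation}\label{claim}
H^q\bigl(\check C(Q_\bullet\otimes_{\overline D_\bullet}\overline L)\bigr)=0\qquad\text{for all } q\ge1 .
\end{equation}
Consider the triangulated functor $\Phi:=\check C(Q_\bullet\otimes^{\mathbb L}_{\overline D_\bullet}-)$ on bounded above complexes of diagrams. It can be computed with any componentwise flat resolution. It sends complexes concentrated in degrees $\le-|S|$ to complexes concentrated in degrees $\le0$. By truncating $\overline L$, we reduce to showing that $\Phi(H^i(\overline L))$ is concentrated in degrees $\le0$ for each $i$.

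Let $F$ be a free resolution of the $\overline D$-module $M^i$. Each $\overline D_J$ is flat as a right $\overline D$-module. By \eqref{cart}, $\overline D_\bullet\otimes_{\overline D}F$ is therefore a componentwise free resolution of $H^i(\overline L)$. It follows that
\[
\Phi(H^i(\overline L))=\check C(Q_\bullet)\otimes_{\overline D}F .
\]
This complex has no cohomology in positive degrees, which proves \eqref{claim}.

$(b)$ Let $Q_J$ be the group of families $(x_{n,l})_{n,l\ge1}$ in $\overline D_J$ for which there is an integer $c\ge0$ with $x_{n,l}\in\G_{n+c}(P_J)$ for all $n$ and $l$. By \eqref{Gmult}, $Q_\bullet$ is a right $\overline D_\bullet$-module. We have
\[
\check C(Q_\bullet)=\varinjlim_c\ \prod_{n,l}\check C(\G_{n+c}(P_\bullet)),
\]
which has no cohomology in positive degrees by \ref{Gacyc}. Since $\overline L$ is finite free in each degree, $\check C(Q_\bullet\otimes\overline L)$ is the complex of families in $\overline C$ satisfying the analogous condition for the filtration $G$.

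Suppose that the lemma fails in degree $q$. For each $l\ge1$, there are then an integer $n_l$ and a cocycle $z_l\in G_{n_l}\overline C^q$ which is not the coboundary of an element of $G_{n_l+l}\overline C^{q-1}$. Put $x_{n,l}:=z_l$ if $n=n_l$, and $x_{n,l}:=0$ otherwise. This family is a cocycle, so it is a coboundary by \eqref{claim}. Hence there is an integer $c$ such that every $z_l$ is the coboundary of an element of $G_{n_l+c}\overline C^{q-1}$. Taking $l\ge c$ gives a contradiction.
\end{proof}

\begin{prop}\label{integral}
We have $H^q(C)=0$ for all $q\ge1$.
\end{prop}

\begin{proof}
Write $\mathrm d$ for the differential of $C$, and let $x\in C^q$ be a cocycle. The map $\mathrm d\colon C^{q-1}\to C^q$ is built from restrictions and finitely many right multiplications. By \ref{Lambda}(a) and (c), we can choose $N$, $n$ and $c$ such that \ref{Lambda}(b) holds, $x\in C^q(N,n)$, and
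\[
\mathrm d\bigl(C^{q-1}(N,n')\bigr)\subset C^q(N,n'+c)\qquad\text{for all } n'\ge1 .
\]
We also take $c$ large enough for \ref{control}.

Put $n_i:=n+i(2c+N)$ and $x_0:=x$. Suppose that we have constructed a cocycle $x_i\in C^q(N,n_i)$. By \ref{control}, there is $y_i\in G_{n_i+c}C^{q-1}$ such that $x_i-\mathrm dy_i$ is divisible by $\pi$. This difference lies in $C^q(N,n_i+2c)$. By \ref{Lambda}(b), it equals $\pi x_{i+1}$ for some $x_{i+1}\in C^q(N,n_{i+1})$. The element $x_{i+1}$ is a cocycle, because $C$ has no $\pi$-torsion.

Since $n_i$ is a linear function of $i$, the series $y:=\sum_i\pi^iy_i$ belongs to $C^{q-1}$. The difference $x-\mathrm dy$ is divisible by every power of $\pi$, so it is zero.
\end{proof}

\begin{theo}\label{AB}
Let $\PP$ be a proper smooth formal $\V$-scheme, and let $T$ be a divisor of $P$ such that $P\setminus T$ is affine. Put $\D=\Ddag$ and $D=H^0(\PP,\D)$.
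\begin{enumerate}
\item[(A)] Every coherent $\D$-module is generated by finitely many global sections.
\item[(B)] Every coherent $\D$-module $\E$ satisfies $H^q(\PP,\E)=0$ for all $q\ge1$.
\end{enumerate}
Moreover, the ring $D$ is left coherent, and $H^0(\PP,-)$ is an equivalence from coherent $\D$-modules to finitely presented $D$-modules.
\end{theo}

\begin{proof}
Assertion (B) follows from \eqref{compute} and \ref{integral}.

For (A), we keep the notation of \ref{resol}. Let $E_I:=\Lambda_I\otimes_{D_I^{(m)}}\E_m(\PP_I)$. This is a finitely generated $\Lambda_I$-module, and
\[
E_I[1/p]=\E(\PP_I),\qquad E_I/\pi E_I=\overline D_I\otimes_{\overline D}M^0 .
\]
So there are finitely many elements of $M^0=H^0(\overline C)$ which generate $E_I/\pi E_I$ for every $I$. Since $H^1(C)=0$ and $C$ has no $\pi$-torsion, these elements lift to $H^0(C)$. The augmentation $\Lambda_\bullet\otimes L\to E_\bullet$ sends the lifts to compatible families of elements of the $E_I$. By \ref{Lambda}(d) and Nakayama's lemma, these elements generate each $E_I$. After inverting $p$, they define global sections of $\E$ which generate $\E$.

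Applying (A) twice shows that every coherent $\D$-module has a global finite presentation. By (B), $H^0(\PP,-)$ is exact on coherent modules. It follows that $H^0(\PP,-)$ and $\D\otimes_D-$ are quasi-inverse equivalences between the two stated categories. Finally, the kernel of a linear map $D^n\to D$ is the module of global sections of a coherent $\D$-module. It is thus finitely generated, and $D$ is left coherent.
\end{proof}

The two main results combine as follows.

\begin{coro}
Keep the hypotheses of \ref{AB} and put $U=P\setminus T$.
\begin{enumerate}
\item[(a)] For every closed subvariety $Y$ of $U$, the category $\Coh(Y/K)$ is equivalent to the category of finitely presented $D$-modules $M$ such that $\D\otimes_DM$ is supported on the closure of $Y$.
\item[(b)] Up to Morita equivalence, the $K$-algebra $D$ depends only on the $k$-variety $U$.
\end{enumerate}
\end{coro}

\begin{proof}
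Assertion (a) follows from \ref{general}(b) and \ref{AB}. Taking $Y=U$, we see that the category of finitely presented $D$-modules depends only on $U$. Its category of ind-objects is the category of all $D$-modules, which proves (b).
\end{proof}

\end{document}
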